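\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\title{Derived functors of divided powers in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the derived functors $L_*\Gamma^d(A,n)$ of the divided powers over the integers, as functors of the abelian group $A$, for all $d$ and $n$. We prove the conjecture of Breen, Mikhailov and Touz\'e, which describes them up to a filtration. The filtration splits naturally when $n$ is even or when $2$ is inverted, and it fails to split over $\Z$ for every odd $n$. For finitely generated $A$ we also give a description with no filtration, at every prime including $2$, by explicit complexes on which homomorphisms act by explicit formulas. As a consequence we obtain the integral homology of the spaces $K(A,n)$, $n\ge2$, as a functor of $A$.
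\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The groups $L_i\Gamma^d(A,n)$ are obtained by deriving the $d$-th divided power functor in the sense of Dold and Puppe \cite{DP}, and evaluating on an abelian group $A$ placed in degree $n$. After regrading they are the summands of the integral homology of the Eilenberg--Mac Lane space $K(A,n+2)$. For $A$ free of finite rank they are also the modules over integral Schur algebras that arise when Ringel duality is iterated \cite{T2}. In both settings the dependence on $A$ is what matters, and it is the subject of this article.

\bigskip

The underlying groups have been known since the work of Cartan \cite{C}, who computed them with a tensor product of elementary complexes attached to a cyclic decomposition of $A$. Cartan also gave a functorial presentation by infinitely many generators and relations. Over a field, the derived functors were determined by Touz\'e \cite{T1}. Over $\Z$ and for arbitrary $A$, the case $d=2$ is due to Baues and Pirashvili \cite{BP} (see also the splitting results in \cite{M}), and the case $d=3$ to Breen and Mikhailov \cite{BM}. For $A$ free, Breen, Mikhailov and Touz\'e \cite{BMT} computed the functors when $n=1$ (Theorem 6.3 there) and when $d\le4$ (Theorem 10.1 there). They proposed a formula for all $A$, $d$ and $n$, valid up to a filtration \cite[Conjecture 11.5]{BMT}, and checked it in the cases just listed. We know of no other case in which it had been proved. More recently, Zakharov \cite{Z} showed that the Dold--Puppe isomorphism between $H_*(K(A,n);\Z)$ and the derived symmetric powers is natural for $n\geq 2$.

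\bigskip

Our results are as follows.
\begin{enumerate}
\item For a connected complex $M$, the algebra $L\Gamma(M)$ is free:
\[
L\Gamma(M)\simeq LS\Big(M\oplus\bigoplus_{p,\ r\ge1}(M/p)^{(r)}\Big).
\]
The equivalence is natural in $M$ if $\pi_1M=0$ or if $2$ is inverted (Theorem \ref{thm:free}).
\item The conjecture of \cite{BMT} holds for all $A$, $d$ and $n$. If $n$ is even, or if $2$ is inverted, it holds with no filtration. For every odd $n$ the filtration is needed over $\Z$ (Theorem \ref{thm:main} and Corollary \ref{cor:conj}).
\item For $A$ finitely generated, every prime $p$ and all $d$ and $n$, the $p$-localization of the functor $L_*\Gamma^d(A,n)$ is the homology of an explicit complex whose differential is divisible by $p$. Homomorphisms act on its generators linearly if $p$ is odd, and with one additional quadratic term if $p=2$ (Theorem \ref{thm:model}). This settles the extension problems that remain in (2).
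\item For $A$ free, these descriptions also give the strict polynomial structure (Proposition \ref{prop:strict}).
\end{enumerate}
Together, (3) and (4) remove the restrictions $n=1$ and $d\le4$ from the main computations of \cite{BMT}.

\bigskip

Section \ref{sec:prelim} collects the required facts on reduction modulo $p$ and on free algebras. In Section \ref{sec:filt} we replace the maximal filtration of \cite{BM,BMT} by the adic filtration of a free resolution of $\Gamma(M)$. This device is Quillen's \cite{Q}. It is effective here because $\Gamma(\Z_{(p)})$ is a complete intersection, so that the associated graded object is a derived symmetric algebra which can be written down. In Section \ref{sec:split} we split the filtration. The main point is that a splitting is specified by data which depend only on the graded vector spaces $\pi_*(M/p)$, and that these data are unique except in one degree at the prime $2$. As in \cite{Z}, naturality then holds in the homotopy category of $2$-connective complexes, though our argument does not use Moore spaces.

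In Section \ref{sec:conj} we iterate this result and obtain the conjecture. Section \ref{sec:model} contains the explicit complexes. They are tensor products of Cartan's elementary complexes, and what is new is the action of homomorphisms on them. The quadratic term at $2$ reflects the non-additivity of Cartan's transpotence, which also underlies the skew Koszul complex of \cite{BMT}. Section \ref{sec:strict} treats strict polynomial structures, and the appendix translates the results for Eilenberg--Mac Lane spaces.

\bigskip

\noindent{\it Notation.} The ground ring $R$ is a principal ideal domain of characteristic zero in which each prime number is a unit or a prime element. Until Section \ref{sec:strict}, only $\Z$ and its localizations are needed. We write $\D$ for the homotopy category of simplicial $R$-modules. The Dold--Kan functors $N$ and $K$ identify it with the derived category of nonnegatively graded chain complexes. Objects of $\D$ are represented by degreewise free modules, $LF(M)$ is obtained by applying $F$ degreewise, and tensor products in $\D$ are derived. Thus $L_iF(A,n)=\pi_iLF(A[n])$. An object is $c$-connective if $\pi_i=0$ for $i<c$, and connected if it is $1$-connective. For an object $X=\bigoplus_dX^d$ graded by weight, we put
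\[
X\sh{s}=\bigoplus_dX^d[sd].
\]
For $s$ even this operation preserves tensor products and algebra structures. The letter $q$ denotes $1$ or a prime power. References to \cite{BMT} use the numbering of the arXiv version.

\section{Derived functors and free algebras}\label{sec:prelim}

\subsection{Reduction modulo $p$}
Let $p$ be a prime number which is not a unit in $R$, and let $k=R/p$. For $X\in\D$ we write $X/p=X\otimes k$, and $\delta:\pi_{i+1}(X/p)\to\pi_iX$ for the connecting map. For a $k$-vector space $V$, we denote by $V^{(r)}$ its base change along the $r$-th power of the Frobenius of $k$, and by $e^{(r)}$ the image of $e\in V$.

Put $W_i(M)=\pi_i(M/p)$. The derived category of $k$ is the category of graded vector spaces, so there is an isomorphism in that category
\begin{equation}\label{eq:formal}
M/p\simeq\bigoplus_iW_i(M)[i]
\end{equation}
which is natural in $M\in\D$. By base change, $L\Gamma^d(M)/p=L\Gamma^d_k(M/p)$. The inclusions of the summands in \eqref{eq:formal} therefore give natural maps
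\[
\iota:L_j\Gamma^d_k(W_i(M),i)\longrightarrow\pi_j(L\Gamma^d(M)/p).
\]

If $V$ has a basis $(e_j)$, then $V[i]$ is represented by the free complex with generators $z_j$ in degree $i+1$ and $x_j$ in degree $i$, where $dz_j=px_j$. A chain map to a free complex $X$ is determined by the images of the $z_j$, which can be any cycles modulo $p$. Its homotopy class is determined by their classes in $H_{i+1}(X/p)$. This gives a bijection
\begin{equation}\label{eq:adj}
\Hom_{\D}(V[i],X)\cong\Hom_k\big(V,\pi_{i+1}(X/p)\big),
\end{equation}
natural in $V$ and $X$. The morphism which corresponds to a linear map $t$ induces $\delta t$ on $\pi_i$.

\subsection{Free divided power algebras}
For a nonnegatively graded complex $C$ of free modules, let
\[
G(C)=\Gamma(C_{\mathrm{even}})\otimes\Lambda(C_{\mathrm{odd}}),
\]
with the derivation that extends the differential of $C$ and satisfies $d\gamma_j(c)=dc\cdot\gamma_{j-1}(c)$. The next lemma is classical.

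\begin{lemma}\label{lem:G}
Let $C$ be concentrated in positive degrees.
\begin{enumerate}
\item[(i)] Let $B$ be a simplicial commutative algebra which is degreewise a free module. A chain map $C\to NB$ extends uniquely to a morphism of differential graded algebras $G(C)\to NB$. Homotopic maps have chain homotopic extensions.
\item[(ii)] If $C$ lies in degrees $1$ and $2$, then $G(C)\to NS(KC)$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With the shuffle product, $NB$ is graded commutative and torsion free. If $c$ has positive even degree, the group $\Sigma_j$ permutes the shuffles occurring in $c^j$ freely and without signs, so $c^j$ is divisible by $j!$. This gives the extension and its uniqueness. The extension factors as $G(C)\to NS(KC)\to NB$. Homotopic chain maps give simplicially homotopic maps $KC\to B$, and hence simplicially homotopic algebra maps $S(KC)\to B$.

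(ii) The subcomplex $C_1$ induces filtrations of both sides which are finite in each weight. Passing to associated graded objects, we may assume that $C$ has zero differential. Both sides take direct sums to tensor products and commute with filtered colimits. So we are left with $C=R[1]$ and $C=R[2]$. These are the computations of the bar constructions of a polynomial algebra and of an exterior algebra on one generator \cite{C}.
\end{proof}

Apply (ii) degreewise to a simplicial free module placed in degree $1$ or $2$. This gives the d\'ecalage isomorphisms of Bousfield and Quillen (see \cite[I.4.3.2]{I}), which are natural and multiplicative:
\begin{equation}\label{eq:dec}
LS(M[1])\simeq L\Lambda(M)\sh1,\qquad LS(M[2])\simeq L\Gamma(M)\sh2 .
\end{equation}
For $j\ge1$ the functor $L\Gamma^j$ preserves connectivity. Hence, if $M$ is $c$-connective,
\begin{equation}\label{eq:conn}
LS^j(M)\ \text{ is }\ \begin{cases}j\text{-connective}&\text{if }c=1,\\ (c+2j-2)\text{-connective}&\text{if }c\ge2.\end{cases}
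\end{equation}

\section{The derived maximal filtration on $\Gamma(M)$}\label{sec:filt}

\subsection{The filtration}
Let $B=\bigoplus_{d\ge0}B^d$ be a simplicial commutative algebra graded by weight, degreewise free as a module, with $B^0=R$. We write $\overline B$ for its augmentation ideal. Let $\Pi B\to B$ be the diagonal of the cotriple resolution defined by $B\mapsto S(\overline B)$. This map is a weak equivalence, and $\Pi B$ is degreewise a polynomial algebra on generators of positive weight. Let $J$ be the augmentation ideal of $\Pi B$ and put $QB=J/J^2$. The $J$-adic filtration is finite in each weight, and
\begin{equation}\label{eq:gr}
J^j/J^{j+1}=S^j(QB).
\end{equation}
These constructions are functorial and commute with base change.

The simplicial free module $QB$ represents the fibre of the cotangent complex of $B$ at the augmentation. We use two standard properties of it \cite{Q}, \cite[Chapters II and III]{I}. First, $Q$ takes tensor products to direct sums, up to weak equivalence. Second, if $B$ is the quotient of a polynomial algebra by a regular sequence, then $QB$ is the two-term complex which sends each relation to its linear part.

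\subsection{The associated graded algebra}
Define functors $T_q:\D\to\D$ by
\[
T_1M=M,\qquad T_{p^r}M=(M/p)^{(r)}\quad(r\ge1),
\]
the latter being zero if $p$ is a unit. They commute with shifts. Let $TM=\bigoplus_qT_qM$, with $T_qM$ in weight $q$. For a free module $A$, the indecomposables of $\Gamma(A)$ are identified with $TA$ by $\gamma_{p^r}(a)\mapsto a^{(r)}$. This is \cite[Lemma 8.2]{BMT} over $\Z$, and follows in general by base change. Thus we have a natural map
\[
v:\overline{\Gamma(M)}\longrightarrow TM .
\]

\begin{proposition}\label{prop:Q}
For every simplicial free module $M$, the map $Q\Gamma(M)\to TM$ induced by $v$ is a weak equivalence. Consequently $L\Gamma(M)$ has a natural filtration, finite in each weight, with associated graded object $LS(TM)$.
\end{proposition}

\begin{proof}
By passing to the diagonal, it suffices to treat a free module $A$. Then $\pi_0Q\Gamma(A)$ is the module of indecomposables, and we must show that the higher homotopy groups vanish. The exponential property, base change and localization reduce this to $A=R=\Z_{(p)}$.

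Put $c_r=(p^r)!/((p^{r-1})!)^p$, an integer of $p$-adic valuation $1$. Sending $x_r$ to $\gamma_{p^r}(1)$ defines a map
\[
\Z_{(p)}[x_0,x_1,\dots]/(f_1,f_2,\dots)\longrightarrow\Gamma(\Z_{(p)}),\qquad f_r=x_{r-1}^p-c_rx_r .
\]
The source is spanned by the monomials whose exponents are less than $p$. These map to unit multiples of the basis elements $\gamma_d(1)$, each occurring once, so the map is an isomorphism. Each sequence $f_r,f_{r-1},\dots,f_1$ is regular, since every term is monic in a variable absent from the preceding terms. Hence $Q\Gamma(\Z_{(p)})$ is the two-term complex $f_r\mapsto-c_rx_r$, whose differential is injective. The last assertion follows from \eqref{eq:gr}.
\end{proof}

\begin{corollary}\label{cor:section}
Let $s:TM\to\overline{L\Gamma(M)}$ be a weight-preserving morphism in $\D$ such that $vs$ is an isomorphism. Then its multiplicative extension $LS(TM)\to L\Gamma(M)$ is an equivalence. Moreover, $\Pi\Gamma(M)$ is weakly equivalent, as a filtered object, to its associated graded object.
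\end{corollary}

\begin{proof}
Write $Q=Q\Gamma(M)$. Since $Q$ is degreewise free, $s$ is represented by a map $Q\to J$, and the composite $u:Q\to J\to Q$ is a homotopy equivalence. The extension $S(Q)\to\Pi\Gamma(M)$ sends $S^{\ge j}(Q)$ into $J^j$ and induces $S^j(u)$ on the quotients. The filtrations are finite in each weight, so both assertions follow.
\end{proof}

\section{The splitting of the filtration}\label{sec:split}

\begin{theorem}\label{thm:free}
For every connected $M\in\D$, the filtration of Proposition \ref{prop:Q} splits, and there is a weight-preserving isomorphism
\[
LS(TM)\xrightarrow{\ \simeq\ }L\Gamma(M)
\]
in the homotopy category of simplicial commutative algebras. It is natural on the full subcategory of $2$-connective objects of $\D$. If $2$ is a unit in $R$, it is natural on all connected objects.
\end{theorem}

\subsection{The first mod $p$ homotopy classes}
Fix $q=p^r>1$ with $p$ not a unit, and fix $i\ge1$. Given a $k$-vector space $V$, choose a free module $A$ with $A/p=V$, and consider the composite
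\[
\theta_V:\ L_{i+1}\Gamma^q_k(V,i)=\pi_{i+1}\big(L\Gamma^q(A[i])/p\big)\xrightarrow{\ \delta\ }\pi_iL\Gamma^q(A[i])\xrightarrow{\ v\ }V^{(r)}.
\]
Every $k$-linear map lifts to the chosen free modules. So $\theta_V$ does not depend on $A$ and is natural in $V$.

\begin{lemma}\label{lem:theta}
The map $\theta_V$ is surjective. It is bijective if $(p,i)\ne(2,1)$.
\end{lemma}

\begin{proof}
We may localize $R$ at $p$. Let $X=L\Gamma^q(A[i])$, and let $Y$ be the weight $q$ part of the ideal $J^2$ in $\Pi\Gamma(KA[i])$. By Proposition \ref{prop:Q} there is a triangle
\[
Y\longrightarrow X\xrightarrow{\ v\ }V^{(r)}[i],
\]
and $Y$ is filtered by the weight $q$ parts of the $LS^j(T(A[i]))$ for $j\ge2$. All weights in $T(A[i])$ are now powers of $p$. If $q$ is a sum of $j$ such powers, then $j\equiv1\pmod{p-1}$. Hence only the terms with $j\ge p$ contribute.

By \eqref{eq:conn}, $Y$ is $(i+2)$-connective if $i\ge2$, and $p$-connective if $i=1$. The same holds for $Y/p$. Therefore
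\[
\pi_{i+1}(X/p)\longrightarrow\pi_{i+1}\big(V^{(r)}[i]/p\big)
\]
is surjective, and is bijective unless $(p,i)=(2,1)$. Finally, $\delta$ maps the target isomorphically onto $V^{(r)}$.
\end{proof}

The connecting map $\delta$ depends on $M$ and not only on $M/p$. The following composite, however, depends only on $W_i(M)$.

\begin{lemma}\label{lem:indep}
Let $M$ be any object of $\D$, and let $W=W_i(M)$. Then the composite
\[
L_{i+1}\Gamma^q_k(W,i)\xrightarrow{\ \iota\ }\pi_{i+1}\big(L\Gamma^q(M)/p\big)\xrightarrow{\ \delta\ }\pi_iL\Gamma^q(M)\xrightarrow{\ v\ }\pi_iT_qM=W^{(r)}
\]
equals $\theta_W$.
\end{lemma}

\begin{proof}
Both maps are natural in $M$. So if a morphism of $\D$ induces an isomorphism on $W_i$, the lemma holds for its source if and only if it holds for its target.

Choose a free module $A$ with $A/p=W$, and let $M'$ be the complex $A\xrightarrow{p}A$ in degrees $i$ and $i-1$. By \eqref{eq:adj}, the identity of $W$ defines a morphism $M'\to M$ which is an isomorphism on $W_i$. The projection $M'\to A[i]$ is also an isomorphism on $W_i$. For $A[i]$ the lemma is the definition of $\theta_W$.
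\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}\label{sec:s}
For $W=W_i(M)$, let $\tau$ be a linear section of $\theta_W$. By Lemma \ref{lem:theta} it exists, and it is unique and natural if $(p,i)\ne(2,1)$. Under \eqref{eq:adj}, the map $\iota\tau$ corresponds to a morphism
\begin{equation}\label{eq:s}
s_{q,i}:W_i(M)^{(r)}[i]\longrightarrow L\Gamma^q(M)\qquad(i\ge1).
\end{equation}
It is natural in $M\in\D$ if $(p,i)\ne(2,1)$. By Lemma \ref{lem:indep}, $vs_{q,i}$ induces the identity of $W_i(M)^{(r)}$ on $\pi_i$.

Now let $M$ be connected. By \eqref{eq:formal}, $T_qM$ is naturally the direct sum of the sources of the maps $s_{q,i}$, $i\ge1$. These maps, for all $q>1$, together with the identity $T_1M=L\Gamma^1(M)$, define a morphism $s:TM\to\overline{L\Gamma(M)}$. The composite $vs$ is the identity on homotopy groups. So Corollary \ref{cor:section} applies, whichever sections $\tau$ were chosen.

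If $M$ is $2$-connective, or if $2$ is a unit, no summand with $(p,i)=(2,1)$ occurs. Then $s$ is natural. Its multiplicative extension is natural too, since $LS$ is left adjoint to the forgetful functor between the homotopy categories. \qed

\section{The derived functors of $\Gamma$ for an arbitrary abelian group}\label{sec:conj}

\subsection{The description of $L_*\Gamma(A,n)$}
Let $n\ge1$ and $m=\lceil n/2\rceil$. Put $F=\Gamma$ if $n$ is even and $F=\Lambda$ if $n$ is odd. For a sequence $\q=(q_1,\dots,q_m)$, each term of which is $1$ or a prime power, set
\[
T_\q=T_{q_m}\circ\dots\circ T_{q_1},\qquad|\q|=q_1\cdots q_m,\qquad\sigma_n(\q)=n+2\sum_{j=2}^m(q_j\cdots q_m-1).
\]
For $M\in\D$ define
\begin{equation}\label{eq:Tn}
\T_n(M)=\bigotimes_\q LF(T_\q M)\sh{\sigma_n(\q)} .
\end{equation}
In this formula $LF^d(T_\q M)$ is shifted by $d\,\sigma_n(\q)$ and is given the weight $d\,|\q|$. Only finitely many factors contribute to each weight.

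\begin{theorem}\label{thm:main}
Let $n\ge1$. The following isomorphisms preserve degrees and weights.
\begin{enumerate}
\item[(i)] If $n$ is even, or if $2$ is a unit in $R$, there is an isomorphism $L\Gamma(M[n])\simeq\T_n(M)$ in $\D$, natural in $M\in\D$.
\item[(ii)] In all cases, $\pi_*L\Gamma(M[n])$ has a natural filtration, finite in each weight, and there is a natural isomorphism $\gr\pi_*L\Gamma(M[n])\cong\pi_*\T_n(M)$.
\item[(iii)] Let $R=\Z$ and let $n$ be odd. Then $L_{4n-1}\Gamma^4(A,n)$ is not isomorphic to the weight $4$ part of $\pi_{4n-1}\T_n(A)$, even as a functor on finitely generated free abelian groups.
\end{enumerate}
\end{theorem}

Following \cite{BMT}, let $\mathcal A_{\le m}$ be the set of sequences of integers $\alpha=(t_1\ge\dots\ge t_m\ge0)$ with $t_1>0$. Let $o(\alpha)$ be the number of distinct positive values in $\alpha$.

\begin{corollary}[Conjecture 11.5 of \cite{BMT}]\label{cor:conj}
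For every abelian group $A$, the group $L_i\Gamma^d(A,n)$ has a finite natural filtration whose associated graded group is naturally isomorphic to the weight $d$ part of
\[
\pi_i\Big(LF(A)\sh n\otimes\bigotimes_{p}\ \bigotimes_{\alpha\in\mathcal A_{\le m}}LF\big(A\otimes(\Z/p)^{\otimes o(\alpha)}\big)\big\langle n+2\textstyle\sum_{j=2}^m(p^{t_j}-1)\big\rangle\Big).
\]
Here all tensor products are derived, and the argument of the factor indexed by $(p,\alpha)$ has weight $p^{t_1}$. If $n$ is even, or after tensoring with $\Z[1/2]$, the functor $L_i\Gamma^d(A,n)$ itself is given by this formula.
\end{corollary}

\begin{proof}
Over $\Z$ we have $T_{p^r}M=M\otimes\Z/p$ for $r\ge1$. So $T_\q A=0$ if $\q$ involves two primes. The other sequences $\q\ne(1,\dots,1)$ correspond to pairs $(p,\alpha)$ by the rule $p^{t_j}=q_j\cdots q_m$. The number of terms $q_j\ne1$ is $o(\alpha)$. Now apply Theorem \ref{thm:main} over $\Z$ and over $\Z[1/2]$.
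\end{proof}

When the tensor product is expanded, terms involving two primes vanish, and one obtains the direct sum displayed in \cite{BMT}. For odd $n$, the general formula printed in the arXiv version shifts $L\Lambda^{d_0}(A)$ by $(n+2)d_0$. This is an indexing slip: the examples in \cite[\S11]{BMT} use the shift $nd_0$, as we do.

\begin{example}
For $n=2$ and any abelian group $A$, the theorem reads
\[
L\Gamma^d(A[2])\simeq\bigoplus_{\sum qd_q=d}\ \bigotimes_qL\Gamma^{d_q}(T_qA)[2d_q].
\]
Let $A$ be free. Then $L_*\Gamma^2(A/2)$ consists of $\Gamma^2_\Z(A/2)$ in degree $0$ and $\Gamma^2_{\F_2}(A/2)$ in degree $1$ \cite{BP}. For $d=4$ we recover \cite[Propositions 9.3 and 9.4]{BMT}. For $d=5$ we find
\begin{align*}
L_*\Gamma^5(A,2)\cong{}&A/5\,[2]\ \oplus\ A\otimes A/2\,[4]\ \oplus\ A\otimes\Gamma^2_\Z(A/2)\,[6]\ \oplus\ \Gamma^2(A)\otimes A/3\,[6]\\
&\oplus\ A\otimes\Gamma^2_{\F_2}(A/2)\,[7]\ \oplus\ \Gamma^3(A)\otimes A/2\,[8]\ \oplus\ \Gamma^5(A)\,[10].
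\end{align*}
\end{example}

\subsection{Proof of Theorem \ref{thm:main}}
Write $n=n'+e$, where $n'\ge0$ is even and $e\in\{1,2\}$.

{\bf Step 1: The split case.} Proposition \ref{prop:Q}, the exponential property and \eqref{eq:dec} give a natural isomorphism
\begin{equation}\label{eq:step}
\gr L\Gamma(M[e])\simeq\bigotimes_qLF(T_qM)\sh e\qquad(M\in\D).
\end{equation}
By Theorem \ref{thm:free}, the right-hand side is naturally isomorphic to $L\Gamma(M[e])$ itself if $e=2$ or if $2$ is a unit.

We argue by induction on $n$. Assertion (i) for the even integer $n'$, applied to $M[e]$, gives a natural isomorphism
\begin{equation}\label{eq:ind}
L\Gamma(M[n])\simeq\bigotimes_\q L\Gamma(T_\q M[e])\sh{\sigma_{n'}(\q)},
\end{equation}
where $\q$ has length $n'/2$. For $n'=0$ this is a tautology, with $\q$ empty and $\sigma_0=0$. Insert \eqref{eq:step} in each factor. The term $LF^d(T_qT_\q M)$ comes from $L\Gamma^{dq}(T_\q M[e])$. Its weight is therefore $dq|\q|$, and its total shift is $d$ times
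\[
q\,\sigma_{n'}(\q)+e=\sigma_n(\q,q).
\]
This proves (i).

{\bf Step 2: The general case.} It remains to prove (ii) for $e=1$. The isomorphism \eqref{eq:ind} is still available. Represent $T_qM$ by the weight $q$ part of $Q\Gamma(M)$, which is a simplicial free module and is strictly functorial in the simplicial free module $M$. In \eqref{eq:ind} replace each $\Gamma$ by $\Pi\Gamma$, and take the tensor product of the adic filtrations. The result is a filtered complex which is strictly functorial in $M$. By \eqref{eq:step} and the computation in Step 1, its associated graded complex is naturally $\T_n(M)$.

By Theorem \ref{thm:free}, each factor is equivalent as a filtered complex to its associated graded complex, although not naturally. All graded pieces are free modules, so the same is true of the tensor product. The spectral sequence therefore degenerates at $E^1$. The spectral sequence is natural in $M$, hence so is the identification of $E^1=\pi_*\T_n(M)$ with the associated graded of the abutment. Every morphism of $\D$ is represented by a map of simplicial free modules, and (ii) follows.

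{\bf Step 3: The obstruction for odd $n$.} Let $A$ be free and put $V=A/2$. By \cite[Theorem 10.1 and Proposition 7.2]{BMT}, $L_{4n-1}\Gamma^4(A,n)$ is the functor $\Phi^4(A)$, which embeds in $\Gamma^2_{\F_2}(V)\otimes V\subset V^{\otimes3}$. On the other hand, the sequence $\q=(1,\dots,1,2)$ has $\sigma_n(\q)=2n-1$. So the weight $4$ part of $\pi_{4n-1}\T_n(A)$ has the summand $L_1\Lambda^2(A/2)$, which is $\Gamma^2_{\F_2}(V)$ by Lemma \ref{lem:G}(ii).

A natural map $\Gamma^2_{\F_2}(V)\to V^{\otimes3}$ sends $\gamma_2(x)$ to $c\,x^{\otimes3}$ for a constant $c$, as one sees by taking $V=\F_2$. The third deviation of $x\mapsto\gamma_2(x)$ vanishes, and that of $x\mapsto x^{\otimes3}$ does not. Hence $c=0$ and the map is zero. This proves (iii). \qed

\section{Explicit complexes for the derived functors of $\Gamma$}\label{sec:model}

Theorem \ref{thm:main} leaves extension problems at the prime $2$, and its right-hand side still contains derived functors. We now remove both. In this section $R$ is a discrete valuation ring with uniformizer the prime number $p$, for instance $\Z_{(p)}$. All modules are finitely generated, and ${}_pB$ denotes the kernel of $p$ on a module $B$.

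\subsection{The description of the complexes}
Let $B$ be a module and let $\epsilon\in\{0,1\}$. Fix a minimal free resolution $P$ of $B[\epsilon]$. It lies in degrees $\epsilon$ and $\epsilon+1$, and its differential is divisible by $p$. Fix an ordered basis $(e_i)$ of the degree one term $P_1$. Let $C$ be the complex with basis $z_{r,i}$ in degree $2$ and $x_{r,i}$ in degree $1$, for $r\ge1$, and with $dz_{r,i}=px_{r,i}$. We put
\[
E_\epsilon(B)=G(P)\otimes G(C),
\]
with $P$ in weight $1$, and with $z_{r,i}$ and $x_{r,i}$ in weight $p^r$. For $p=2$ we also define elements of degree one:
\[
y_{0,i}=e_i,\qquad y_{1,i}=x_{1,i}+\tfrac12(de_i)\,e_i,\qquad y_{r,i}=x_{r,i}\quad(r\ge2).
\]

Let $f:B\to B'$ be a homomorphism. Choose a lift $f:P\to P'$ and write $f(e_j)=\sum_if_{ij}e'_i$. We define $E_\epsilon(f)$ to be the morphism of differential graded algebras which is $G(f)$ on $G(P)$ and satisfies
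\begin{equation}\label{eq:action}
z_{r,j}\longmapsto
\begin{cases}
\displaystyle\sum_if_{ij}^{p^r}z'_{r,i}&\text{if $p$ is odd},\\[12pt]
\displaystyle\sum_if_{ij}^{2^r}z'_{r,i}+\sum_{i<l}(f_{ij}f_{lj})^{2^{r-1}}\,y'_{r-1,i}\,y'_{r-1,l}&\text{if $p=2$}.
\end{cases}
\end{equation}
The image of $x_{r,j}=dz_{r,j}/p$ is then forced. It exists because the differential of $E_\epsilon(B')$ is divisible by $p$. The right-hand side of \eqref{eq:action} has divided powers, since a product of two elements of degree one has square zero.

Next consider words in the letters $a_r$ ($r\ge0$), of length $2$, and $b_r$ ($r\ge1$), of length $1$. The letters act on modules by
\[
a_0(B)=B,\qquad a_r(B)=(B/pB)^{(r)},\qquad b_r(B)=({}_pB)^{(r)}\qquad(r\ge1).
\]
Let $w=c_1\cdots c_l$ be a word, possibly empty, whose letters have subscripts $r_1,\dots,r_l$. Let $\lambda(w)$ be the sum of the lengths of its letters, and put
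\[
A_w=c_l(\cdots c_1(A)\cdots),\qquad|w|=p^{r_1+\dots+r_l},\qquad\sigma(w)=2\sum_{j=1}^lp^{r_{j+1}+\dots+r_l}.
\]
Thus $A_w$ is $A$, or a Frobenius twist of $A/pA$ or of ${}_pA$. Define
\begin{equation}\label{eq:En}
\E_n(A)=\bigotimes_{\lambda(w)=n}E_0(A_w)\sh{\sigma(w)}\ \otimes\bigotimes_{\lambda(w)=n-1}E_1(A_w)\sh{\sigma(w)} .
\end{equation}
The weight $d$ part of $E_\epsilon(A_w)$ is shifted by $d\,\sigma(w)$ and is given the weight $d\,|w|$. For $f:A\to A'$, let $\E_n(f)$ be the tensor product of the maps $E_\epsilon(f_w)$.

\begin{theorem}\label{thm:model}
For all $n\ge0$ there are weight-preserving multiplicative isomorphisms $\psi_A:\E_n(A)\simeq L\Gamma(A[n])$ in $\D$ such that
\[
L\Gamma(f[n])\circ\psi_A=\psi_{A'}\circ\E_n(f)
\]
for every homomorphism $f:A\to A'$ and every choice of lifts. In particular $H_*\E_n(A)$ is a functor of $A$, and there is a natural isomorphism of algebras
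\[
L_*\Gamma(A,n)\cong H_*\E_n(A).
\]
\end{theorem}

\begin{example}\label{ex:free}
Let $A$ be free over $\Z_{(p)}$, and resolve $A/p$ by $A\xrightarrow{p}A$. The proof will show that the coefficients in \eqref{eq:action} matter only modulo $p$. For $p$ odd we may therefore let $f$ act on the $z_{r,j}$ by its own matrix. Then $\E_n(A)$ is a complex of functors of $A$. It is the tensor product of $G(A[n])$ with copies of the Koszul and divided power de Rham complexes of $A$, their differentials being multiplied by $p$.

For $n=1$ and any $p$ we have $\E_1(A)=E_1(A)$. For $p$ odd, the reduction of $d/p$ modulo $p$ is the Koszul differential of \cite[Theorem 6.3]{BMT}. For $p=2$, formula \eqref{eq:action} says that $z_{r,i}$ transforms like $\gamma_2(y_{r-1,i})$, and we obtain the skew Koszul differential of that theorem.
\end{example}

\subsection{The cases $n=0$ and $n=1$}

\begin{proposition}\label{prop:blocks}
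There are weight-preserving multiplicative isomorphisms in $\D$
\[
E_0(B)\simeq L\Gamma(B),\qquad E_1(B)\otimes\bigotimes_{r\ge1}L\Gamma(b_r(B))\sh2\simeq L\Gamma(B[1]),
\]
where $b_r(B)$ has weight $p^r$. They commute in $\D$ with the maps induced by any homomorphism $f$, which acts on $E_\epsilon$ by $E_\epsilon(f)$.
\end{proposition}

\begin{proof}
{\bf Step 1: The comparison map.} Let $X=N\Gamma(KP)$. If $\epsilon=0$, this is the normalized bar construction of $\Gamma(P_1)$ with coefficients in $\Gamma(P_0)$. If $\epsilon=1$, it contains the normalized bar construction of $\Gamma(P_1)$. In both cases, for $g,g'$ of positive weight in $\Gamma(P_1)$,
\[
d[g|g']=\Gamma(d)(g)\,[g']-[gg'],
\]
and the first term vanishes if $\epsilon=1$. The complex $P/p$ has zero differential. So $W_1:=W_1(P)$ equals $P_1/p$, and $\iota$ is induced by the inclusion in $X/p$ of the bar construction of $\Gamma_k(W_1)$.

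We define a morphism of differential graded algebras $\varphi:E_\epsilon(B)\to X$. On $G(P)$ it extends the inclusion of $P$ as the weight one part of $X$, and it is the identity on $\Gamma(P_0)=X_0$. This part of $\varphi$ is strictly natural in $P$. Let $\varphi(z_{r,i})$ be a chain of weight $p^r$ whose reduction modulo $p$ is a cycle representing $\iota\tau(e_i^{(r)})$, where $\tau$ is as in Section \ref{sec:s}. Put $\varphi(x_{r,i})=d\varphi(z_{r,i})/p$, and extend by Lemma \ref{lem:G}(i). By construction, $\varphi|_C$ represents the sum of the maps $s_{p^r,1}$ of \eqref{eq:s}.

For $p=2$ we must specify $\tau$. With $h=2^{r-1}$, we take
\[
\varphi(z_{r,i})=[\gamma_he_i\,|\,\gamma_he_i].
\]
Write $de_i=2u_i$, so that $u_i=0$ if $\epsilon=1$. Then
\begin{equation}\label{eq:x}
\varphi(x_{r,i})=2^{h-1}\gamma_h(u_i)\,[\gamma_he_i]-\tfrac12\tbinom{2h}{h}\,[\gamma_{2h}e_i],
\end{equation}
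and $\frac12\binom{2h}{h}$ is odd. Applied to the complex $P_1[1]$, this formula shows that our choice does define a section $\tau$ of $\theta_{W_1}$. Since $2^{h-1}$ is odd only for $r=1$, it also shows that
\begin{equation}\label{eq:y}
\varphi(y_{r,i})\equiv[\gamma_{2^r}e_i]\pmod2\qquad\text{for all }r\ge0 .
\end{equation}

{\bf Step 2: The equivalence for $\epsilon=1$.} We have $W_2(P)={}_pB$, so $TP$ is the direct sum of $P$, of $C$, and of the $b_r(B)[2]$. By Lemma \ref{lem:G}(ii), $E_1(B)\simeq LS(P\oplus C)$. By \eqref{eq:dec}, $LS(b_r(B)[2])\simeq L\Gamma(b_r(B))\sh2$. Under these identifications, the product of $\varphi$ with the multiplicative extensions of the maps $s_{p^r,2}$ is the equivalence constructed in Section \ref{sec:s}. This is the second isomorphism of the proposition. In particular, $\varphi$ is a quasi-isomorphism if $\epsilon=1$ and $B$ is free.

{\bf Step 3: The equivalence for $\epsilon=0$.} Consider the projection $P\to P_1[1]$ and the induced map $X\to\widetilde X=N\Gamma(KP_1[1])$. Composing $\varphi|_C$ with it gives a choice $\widetilde\varphi:E_1(P_1)\to\widetilde X$ of the map of Step 1 for the free module $P_1$. By Step 2, $\widetilde\varphi$ is a quasi-isomorphism. Put $W_0=P_0/p$. Then
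\[
H_*(E_0(B)/p)=\Gamma_k(W_0)\otimes H_*(E_1(P_1)/p),\qquad H_*(X/p)=\Gamma_k(W_0)\otimes H_*(\widetilde X/p).
\]
The map $H_*(\varphi/p)$ is a map of free weight-graded $\Gamma_k(W_0)$-modules. Modulo the augmentation ideal it becomes $H_*(\widetilde\varphi/p)$, so it is an isomorphism. In each weight the complexes are degreewise finitely generated and free. Nakayama's lemma then shows that $\varphi$ is a quasi-isomorphism.

{\bf Step 4: Naturality.} The maps $s_{p^r,2}$ are natural. So it suffices to prove that the two algebra maps
\[
f_*\varphi,\quad\varphi'E_\epsilon(f)\ :\ G(P)\otimes G(C)\longrightarrow X'
\]
are chain homotopic. They agree on $G(P)$, and each is the product of its restrictions to $G(P)$ and $G(C)$. By Lemma \ref{lem:G}(i), it is enough to show that their restrictions to $C$ are homotopic. By \eqref{eq:adj}, this means that the two images of $z_{r,j}$ have the same class in $H_2(X'/p)$.

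For $p$ odd this follows from the naturality of $\tau$, since $(fe_j)^{(r)}=\sum_if_{ij}^{p^r}(e'_i)^{(r)}$.

Let $p=2$. Every element $g$ of the augmentation ideal of $\Gamma_k(W'_1)$ has square zero. So $[g|g]$ is a cycle of the bar construction, and we denote its class by $\omega(g)$. For $c\in k$ we have
\[
\omega(cg)=c^2\omega(g),\qquad\omega(g+g')=\omega(g)+\omega(g')+[g]\cdot[g'].
\]
Moreover $[gg']=d[g|g']$ and $[gg'|gg']=d[g|g'|gg']$. It follows that $\omega(g)$ depends only on the class of $g$ modulo decomposable elements. With $h=2^{r-1}$, we have $\gamma_h(fe_j)\equiv\sum_if_{ij}^h\gamma_h(e'_i)$ modulo decomposables. Hence the class of $f_*\varphi(z_{r,j})$ is
\[
\omega(\gamma_h(fe_j))=\sum_if_{ij}^{2h}\,\omega(\gamma_he'_i)+\sum_{i<l}(f_{ij}f_{lj})^h\,[\gamma_he'_i]\cdot[\gamma_he'_l].
\]
By \eqref{eq:y}, this is the class of the image under $\varphi'$ of the right-hand side of \eqref{eq:action}.
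\end{proof}

\subsection{Proof of Theorem \ref{thm:model}}
For $n=0$ the only word is the empty one, and the theorem is the first isomorphism of Proposition \ref{prop:blocks}. For $n=1$ the words are the empty word and the letters $b_r$. The theorem follows from the second isomorphism, with the first applied to each $b_r(A)$.

Let $n\ge2$. By \eqref{eq:formal} there is a natural decomposition
\[
T(A[n])\simeq\bigoplus_{r\ge0}a_r(A)[n]\ \oplus\ \bigoplus_{r\ge1}b_r(A)[n+1].
\]
Theorem \ref{thm:free} and \eqref{eq:dec} therefore give a natural multiplicative isomorphism
\[
L\Gamma(A[n])\simeq\bigotimes_cL\Gamma\big(c(A)[n-\lambda(c)]\big)\sh2,
\]
where $c$ runs over all letters and $c(A)$ has weight $|c|$. Apply the induction hypothesis to each factor. The weight $d$ part of the complex indexed by a word $w$ then lies in $L\Gamma^{d|w|}(c(A)[n-\lambda(c)])$. Its total weight is $d\,|cw|$, and its total shift is $d(\sigma(w)+2|w|)=d\,\sigma(cw)$. Each word of length $n$ or $n-1$ occurs exactly once as $cw$. This gives \eqref{eq:En}, and the compatibility with homomorphisms is inherited from the factors. \qed

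\section{The strict polynomial structure}\label{sec:strict}

Let $A$ be a finitely generated free abelian group. As in the proof of Theorem \ref{thm:main}, represent $T_q$ by the weight $q$ part of $Q\Gamma$. Then each weight component of $\T_n(A)$ is a complex of strict polynomial functors of $A$, with finitely generated free values.

Let $\Z(t)$ be the localization of $\Z[t]$ at the polynomials whose coefficients are coprime. Each of its elements is an integer times a unit. So it is a principal ideal domain whose primes are the prime numbers, with residue fields $\F_p(t)$. It is an admissible ground ring, and it is faithfully flat over $\Z$.

\begin{proposition}\label{prop:strict}
For $A$ free of finite rank, the filtrations and the isomorphisms of homotopy groups given by Theorem \ref{thm:main} over $\Z$ and $\Z[1/2]$ are strict polynomial. In Theorem \ref{thm:model} over $\Z_{(p)}$, the strict polynomial structure of $H_*\E_n(A)$ is determined by the maps $\E_n(f)$ for matrices $f$ with entries in $\Z(t)_{(p)}$.
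\end{proposition}

\begin{proof}
Let $R$ be one of $\Z$, $\Z[1/2]$, $\Z_{(p)}$, and put $R'=R\otimes\Z(t)$. A strict polynomial structure of weight $d$ is an action of the modules $\Gamma^d(H)$, where $H=\Hom(A,A')$. A map $f\in H\otimes R'$ acts on the base change through $\gamma_d(f)$.

These elements $\gamma_d(f)$ span $\Gamma^d(H)\otimes R'$. Indeed, this can be checked modulo each maximal ideal, and the residue fields are infinite. By faithful flatness, the strict polynomial structure is therefore determined by the action of the $R'$-linear maps. For the same reason, a natural transformation is strict polynomial as soon as its base change commutes with all $R'$-linear maps.

The constructions $\Pi$, $Q$, $v$, $\theta$, the isomorphisms \eqref{eq:formal}, \eqref{eq:adj}, \eqref{eq:dec}, and hence the natural maps $s_{q,i}$, all commute with the base change $R\to R'$. The choices made in Section \ref{sec:model} base change to admissible choices. So the base changes of our filtrations and isomorphisms are those given by Theorems \ref{thm:main} and \ref{thm:model} over $R'$. These are compatible with all $R'$-linear maps.
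\end{proof}

\begin{remark}
The decomposition of Theorem \ref{thm:main}(i) cannot be lifted to the derived category of strict polynomial functors. There, $L\Gamma^d(A[n])$ is a shift of the image of $\Gamma^d$ under a power of Ringel duality, which is a self-equivalence \cite{T2}. Its endomorphism ring is therefore $\Z$, so it is indecomposable. Related non-formality results for diagrams of Eilenberg--Mac Lane spaces are proved in \cite{ST}.
\end{remark}

\appendix

\section{The integral homology of $K(A,n)$}

Zakharov \cite{Z} proved that the Dold--Puppe isomorphism $H_*(K(A,j);\Z)\cong L_*S(A,j)$ is multiplicative and natural in the finitely generated abelian group $A$, for $j\ge2$. Both sides commute with filtered colimits, so it extends naturally to all abelian groups. By \eqref{eq:dec}, we obtain
\[
H_*(K(A,n+2);\Z)\cong\pi_*\big(L\Gamma(A[n])\sh2\big)\qquad(n\ge0).
\]
Theorems \ref{thm:main} and \ref{thm:model} now give the following.

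\begin{corollary}
\begin{enumerate}
\item[(i)] Let $n\ge1$ and let $A$ be any abelian group. Up to a natural filtration, $H_*(K(A,n+2);\Z)$ is naturally isomorphic to
\[
\pi_*\Big(\bigotimes_\q LF(T_\q A)\big\langle\sigma_n(\q)+2|\q|\big\rangle\Big).
\]
No filtration is needed if $n$ is even or if $2$ is inverted.
\item[(ii)] Let $n\ge0$, let $p$ be any prime, and let $A$ be a finitely generated abelian group. There is a natural isomorphism of graded algebras
\[
H_*(K(A,n+2);\Z_{(p)})\cong H_*\big(\E_n(A\otimes\Z_{(p)})\sh2\big),
\]
where homomorphisms act on the right-hand side by \eqref{eq:action}.
\end{enumerate}
\end{corollary}

\end{document}
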